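# The Kühnel–Lassmann tori are not vertex-minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kühnel and Lassmann triangulated the $d$-torus with $2^{d+1}-1$ vertices, and Lutz conjectured that this is minimal. We disprove the conjecture for every $d\ge15$ and construct triangulations with $O(1.976^d)$ vertices. We also construct complexes homotopy equivalent to the $d$-torus with $2^{d/2+o(d)}$ vertices. All calculations can be checked by hand.

## 1. Introduction

Let $\nu(T^d)$ be the least number of vertices of a simplicial complex homeomorphic to the $d$-torus. The covering type $\operatorname{ct}(T^d)\le\nu(T^d)$ is the least number of vertices of a complex homotopy equivalent to it.

**Previous results.** The best known general bounds are
$$\exp(\Omega(\sqrt d))\le \operatorname{ct}(T^d)\le\nu(T^d)\le 2^{d+1}-1 .$$
The lower bound is due to Frick, Hosseini, Myzelev, Narnapatti and Vasileuski [4], who improved the quadratic bound of Arnoux and Marin [1]. The upper bound is the 1988 construction of Kühnel and Lassmann [5].

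Lutz [8, Conjecture 21] conjectured that $\nu(T^d)=2^{d+1}-1$. This is classical for $d\le2$, and Lee, Lim and Nevo [6] recently proved it for $d=3$. They further conjectured that every complex with the cohomology ring of $T^d$ has at least $2^{d+1}-1$ vertices [6, Conjecture 4.1].

**New results.** Both conjectures fail by an exponential factor.

**Theorem 1.**

(a) For $d\ge7$ we have $\nu(T^d)\le 61\cdot2^{d-5}+2599$. Hence $\nu(T^d)<2^{d+1}-1$ for every $d\ge15$. For example, $\nu(T^{15})\le65063<65535$.

(b) For every $d\geq 1$ we have $\nu(T^d)\le45\cdot1.976^{\,d}$.

The triangulations are explicit and PL homeomorphic to the standard torus.

**Theorem 2.** As $d\to\infty$, we have $\operatorname{ct}(T^d)\le 2^{d/2+O(\sqrt{d\log d})}$.

We do not decide Lutz's conjecture for $4\le d\le14$, nor determine the true growth of $\nu(T^d)$.

**Method.** The starting point is the signed-complex viewpoint in Chang's proof that $\nu(\mathbb{RP}^5)=24$ [2]. There a complex and its double cover are replaced by a *signature* $s$, which selects one lift of each pair of vertices. The complex then lies in the completion $\mathcal B(s)$, whose faces are the sets on which these lifts are consistent. Chang classifies small signatures to prove a lower bound.

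We use this viewpoint constructively, with $\mathbb Z^d$ in place of $\mathbb F_2$: we find signatures on few vertices whose completions contain a torus. For Theorem 1, the main new step removes half of the vertices of the Freudenthal triangulation while creating only quadratically many new edge directions. A signature for the resulting edges comes from a sequence with distinct subset sums. For Theorem 2, the vertices are random and the signature selects the shortest lift.

## 2. Signatures and blocks

The following quotient criterion is standard.

**Lemma 3.** Let a lattice $\Lambda$ act on a simplicial complex $Y$, freely on the vertices and with finitely many vertex orbits. Suppose that, for every vertex $v$, the set consisting of $v$ and its neighbours meets each orbit at most once. Then $\Lambda$ acts freely on $|Y|$, and the images of the simplices form a simplicial complex $K$ on the set of orbits with $|K|\cong|Y|/\Lambda$.

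*Proof.* The vertices of a simplex lie in distinct orbits. So an element preserving a nonempty simplex fixes its vertices and is trivial. If two simplices have the same image, translate one so that they share a vertex $v$. The hypothesis at $v$ then shows that they coincide. Thus $|Y|/\Lambda\to|K|$ is a continuous bijection from a compact space to a Hausdorff space. ∎

Choose a representative $\tilde u$ of each orbit $u$. The hypothesis says that setting $s_{uv}=\lambda$ whenever $\tilde u$ is adjacent to $\tilde v+\lambda$ gives a well-defined signature on the edges of $K$. We now describe a way to produce such signatures that behaves well under products.

A *periodic triangulation* of dimension $k$ is an abstract simplicial complex $Y$ such that:

- its vertex set is a full-rank lattice $C\subset\mathbb R^k$;
- it is invariant under translation by $C$;
- there is a $C$-equivariant PL homeomorphism $|Y|\to\mathbb R^k$, not necessarily linear on simplices.

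Let $E(Y)\subset C$ consist of $0$ and all differences of adjacent vertices.

**Definition.** A *block* of modulus $n$ and height $h$ is a periodic triangulation $Y$ with a homomorphism $\varphi:C\to\mathbb Z$ such that

1. $0<|\varphi(u)|\le h$ for every nonzero $u\in E(Y)$;
2. $\varphi \bmod n$ is injective on $E^+(Y)=\{u\in E(Y):\varphi(u)\ge0\}$.

**Lemma 4.** A block of dimension $k$ and height $h$ gives a PL triangulation of $T^k$ with at most $2h+1$ vertices.

*Proof.* Since $E(Y)=E^+(Y)\cup-E^+(Y)$, the map $\varphi$ embeds $E(Y)$ in $[-h,h]$. Apply Lemma 3 with $\Lambda=\ker(\varphi\bmod(2h+1))$. ∎

**Lemma 5.** Blocks with (dimension, modulus, height) equal to $(k_1,n_1,h_1)$ and $(k_2,n_2,h_2)$ give a block with parameters
$$(k_1+k_2,\ n_1n_2,\ h_1+n_1h_2).$$

*Proof.* Order the vertices of each simplex of $Y_i$ by $\varphi_i$. These orders are compatible with faces and with translations. They therefore define the usual staircase triangulation $Y$ of $|Y_1|\times|Y_2|$, whose simplices are the chains in the products of ordered simplices. This is a periodic triangulation on $C_1\times C_2$, and its edge vectors lie in $\pm(E^+(Y_1)\times E^+(Y_2))$.

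Put $\varphi(u_1,u_2)=\varphi_1(u_1)+n_1\varphi_2(u_2)$. Condition 1 holds with the stated height, and $E^+(Y)\subseteq E^+(Y_1)\times E^+(Y_2)$. On this set, $\varphi\bmod n_1$ determines $u_1$, and then $\varphi\bmod n_1n_2$ determines $u_2$. ∎

The line with vertex set $\mathbb Z$ is a block with parameters $(1,2,1)$. Its $d$th power has parameters $(d,2^d,2^d-1)$, and Lemma 4 recovers the Kühnel–Lassmann bound. To beat that bound in high dimensions, it suffices to find one block of dimension $k$ with modulus less than $2^k$.

## 3. Removing the odd vertices of the Freudenthal triangulation

### 3.1 The construction

Fix an odd $k\ge3$, and put $m=k+1$ and $I=\{0,1,\dots,k\}$. Let $e_1,\dots,e_k$ be the standard basis of $\mathbb Z^k$, and let $e_0=-(e_1+\dots+e_k)$. For $A\subseteq I$ write $e_A=\sum_{\alpha\in A}e_\alpha$. The only linear relation among the $e_\alpha$ is $e_I=0$. In particular, a nonempty set $A$ is determined by $e_A$.

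The Freudenthal triangulation $F$ of $\mathbb R^k$ has vertex set $\mathbb Z^k$. Its facets are the vertex sets of closed walks that use each step $e_0,\dots,e_k$ exactly once. Its nonempty simplices are therefore the vertex sets of closed walks with steps $e_{A_1},\dots,e_{A_q}$, where $(A_1,\dots,A_q)$ is an ordered partition of $I$ into nonempty sets.

The *colour* of $t\in\mathbb Z^k$ is its coordinate sum modulo $m$. A step $e_A$ raises the colour by $|A|$. So the vertices of a simplex $\tau$ have distinct colours, and its walk visits them in the cyclic order of their colours. For $t\in\tau$, let $A_\tau(t)$ be the set labelling the step that leaves $t$.

Since $m$ is even, we may call a point *even* or *odd* according to its colour. Let $C$ be the lattice of even points. For odd $t$ and $B\subseteq I$, put
$$\Delta(t,B)=\{t+e_\alpha:\alpha\in B\}\subset C .$$
For $\tau\in F$ define
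$$\hat\tau=\{t\in\tau:t\text{ even}\}\ \cup\bigcup_{t\in\tau\text{ odd}}\Delta(t,A_\tau(t)).$$
Let $Y_k$ be the complex of all subsets of the sets $\hat\tau$. It has vertex set $C$ and is $C$-invariant.

**Lemma 6.** Every element of $E(Y_k)$ has the form $e_A$ with $A\subseteq I$ and $|A|$ even, or the form $e_\alpha-e_\beta$ with $\alpha,\beta\in I$.

*Proof.* Two vertices of $\hat\tau$ arising from the same odd vertex of $\tau$ differ by some $e_\alpha-e_\beta$.

Vertices arising from distinct $t,t'\in\tau$ have the form $t+e_B$ and $t'+e_{B'}$, with $B\subseteq A_\tau(t)$ and $B'\subseteq A_\tau(t')$ possibly empty. Following the walk from $t$ to $t'$ gives $t'-t=e_A$, where $A$ contains $A_\tau(t)$ and is disjoint from $A_\tau(t')$. The two vertices thus differ by $e_{(A\setminus B)\cup B'}$. This index set has even size because both vertices are even. ∎

So a vertex of $Y_k$ has at most $2^k-2+k(k+1)$ neighbours, compared with $2^{k+1}-2$ in $F$. For other nonstandard periodic triangulations, in dimensions four and five, see [3].

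**Proposition 7.** $Y_k$ is a periodic triangulation of dimension $k$.

The proof occupies the rest of this section.

### 3.2 A subdivision and a map

Each colour class of $\hat\tau$ is a single point or a set $\Delta(t,A_\tau(t))$. Indeed, if $\tau$ contains an odd $t$ and a point $t'$ of the next colour, then $\Delta(t,A_\tau(t))=\{t'\}$. Hence the monochromatic faces of $Y_k$ with at least two vertices are the sets $\Delta(t,B)$ with $t$ odd and $|B|\ge2$. Such a face determines $(t,B)$, because a nonzero vector $e_\alpha-e_\beta$ determines $(\alpha,\beta)$.

Every simplex of $Y_k$ is the join of its colour classes. Subdivide each colour class barycentrically and take joins. This gives a subdivision $Y'$ of $Y_k$. Its vertices are the points of $C$ and the barycentres $p(t,B)$ of the faces $\Delta(t,B)$ with $|B|\ge2$. Its simplices correspond to families of nonempty monochromatic subsets of a single $\hat\tau$ in which any two sets of the same colour are nested.

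Define $f:|Y'|\to\mathbb R^k$ to be linear on the simplices of $Y'$, with
$$f(v)=v\quad(v\in C),\qquad f(p(t,B))=\tfrac23\,t+\tfrac13\,(t+e_B).$$
This map is $C$-equivariant. We will show that it is a homeomorphism.

Call $p(t,B)$ an *arc* with *tail* $t$ and *head* $t+e_B$. The head equals the tail when $B=I$. The *support* of a simplex of $Y'$ consists of its vertices in $C$ together with the heads and tails of its arcs.

The support is always a simplex of $F$. To see this, suppose that the simplex lies in the subdivision of $\hat\tau$. For each odd $t\in\tau$, it uses a chain of sets $B_1\subset\dots\subset B_q\subseteq A_\tau(t)$. Inserting the points $t+e_{B_j}$ into the walk of $\tau$ refines its ordered partition. The result is a simplex of $F$ containing the support.

The map $f$ sends the relative interior of a simplex into the relative interior of its support. So for each facet $\sigma$ of $F$ we have
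$$f^{-1}(|\sigma|)=|Y'_\sigma|,$$
where $Y'_\sigma$ is the finite subcomplex of simplices supported in $\sigma$.

It now suffices to prove that $f:|Y'_\sigma|\to|\sigma|$ is bijective for every $\sigma$. For then $f$ is a bijection, and by compactness its inverse is continuous on each member of the locally finite closed cover $\{|\sigma|\}$.

### 3.3 The complex over one facet

Write $\sigma=\{t_j:j\in\mathbb Z/m\}$, where $t_j$ has colour $j$. The vertices of $Y'_\sigma$ are the $t_j$ with $j$ even, and the arcs $p_{i,l}$ with tail $t_i$ and head $t_{i+l}$, for $i$ odd and $2\le l\le m$. The set $B$ of the arc $p_{i,l}$ consists of the labels of the $l$ steps following $t_i$. Say that $p_{i,l}$ *covers* the indices
$$i+2,\ \dots,\ i+l-1 .$$
Note that $i+1$ is not covered.

**Claim.** A nonempty set $\rho$ of these vertices is a simplex of $Y'$ if and only if no arc of $\rho$ covers the index of an even point of $\rho$ or the index of the tail of an arc of $\rho$.

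*Proof.* Suppose that $\rho$ is a simplex in the subdivision of $\hat\tau$ and contains $p_{i,l}$. Then $t_i\in\tau$ and $|A_\tau(t_i)|\ge l$. So $\tau$ has no vertex of colour $i+1,\dots,i+l-1$, and $\hat\tau$ has none of colour $i+2,\dots,i+l-1$. All tails of arcs of $\rho$ lie in $\tau$, and all even points of $\rho$ lie in $\hat\tau$. The condition follows.

Conversely, assume the condition. Let $\tau\subseteq\sigma$ consist of the tails of the arcs of $\rho$, and of those even $t_j\in\rho$ for which $t_{j-1}$ is not such a tail. If $p_{i,l}=p(t_i,B)\in\rho$, then none of $t_{i+1},\dots,t_{i+l-1}$ lies in $\tau$, so $B\subseteq A_\tau(t_i)$. The faces $\Delta(t_i,B)$ of the arcs with tail $t_i$ are nested, and they all contain $t_{i+1}$. Hence $\rho$ is a simplex in the subdivision of $\hat\tau$. ∎

Write a point of $|Y'_\sigma|$ as a convex combination
$$\sum_{j\text{ even}}y_jt_j+\sum_{i,l}3z_{i,l}\,p_{i,l},$$
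and set
$$y_i=2\sum_l z_{i,l}\quad(i\text{ odd}),\qquad r_j=\sum_{i+l\equiv j}z_{i,l}\quad(j\in\mathbb Z/m).\tag{1}$$
By the Claim, a convex combination lies in $|Y'_\sigma|$ exactly when
$$z_{i,l}>0\ \Longrightarrow\ y_j=0\text{ for every }j\text{ covered by }p_{i,l}.\tag{2}$$
Its image under $f$ has barycentric coordinates
$$\lambda_j=y_j+r_j.\tag{3}$$
We must therefore show that, for any $\lambda_j\ge0$ with $\sum_j\lambda_j=1$, the system (1)–(3) has exactly one nonnegative solution. The coefficients of any solution automatically sum to one.

### 3.4 Solving the system

Suppose that a solution is given. For odd $i$, let $D_i$ be the sum of $z$ over the arcs that cover $i$ or have head $t_i$. Let $w_i$ be the sum of $z$ over the arcs that cover $i+1$.

The arcs counted by $D_i$ are exactly those that have head $t_i$, have head $t_{i+1}$, or cover $i+1$. Arcs of the last two kinds cover $i$. The arcs counted by $D_{i+2}$ are exactly those that have tail $t_i$ or cover $i+1$. Using (2), we obtain for every odd $i$
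$$D_i=r_i+r_{i+1}+w_i,\qquad y_i\,(r_{i+1}+w_i)=0,\qquad y_{i+1}w_i=0,\tag{4}$$
$$D_{i+2}=\tfrac12y_i+w_i.\tag{5}$$

**Step 1: the system (3)–(5) has exactly one nonnegative solution $(y,r,w,D)$.**

Write $x_+=\max(x,0)$. Given $D_i\ge0$, equations (3) and (4) have a unique nonnegative solution in $y_i,y_{i+1},r_i,r_{i+1},w_i$. It is determined by
$$r_i=\min(\lambda_i,D_i),\qquad r_{i+1}=\min\bigl(\lambda_{i+1},(D_i-\lambda_i)_+\bigr).$$
In particular $y_i=(\lambda_i-D_i)_+$ and $w_i=(D_i-\lambda_i-\lambda_{i+1})_+$. Equation (5) becomes $D_{i+2}=g_i(D_i)$, where
$$g_i(x)=\tfrac12(\lambda_i-x)_++(x-\lambda_i-\lambda_{i+1})_+ .$$
So solutions correspond to fixed points of $G=g_{m-1}\circ\dots\circ g_3\circ g_1$ on $[0,\infty)$.

Each $g_i$ is continuous and piecewise linear, with slopes in $\{-\frac12,0,1\}$. On a piece where every factor has slope $1$, we have $G(x)=x-1$. On every other piece, the slope of $G$ is less than $1$. Hence $G(x)-x$ is nonincreasing, and it is strictly decreasing except where it equals $-1$. It is nonnegative at $0$ and equals $-1$ at $1$. Thus it has exactly one zero.

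**Step 2: this solution comes from exactly one $z\geq 0$ satisfying (1) and (2).**

Let $J=\{i\text{ odd}:y_i>0\}$. If $J$ is empty, then (4) and (5) give $D_i-D_{i+2}=r_i+r_{i+1}$ for all odd $i$. Summing around the cycle gives $r=0$. So $z=0$ works, and it is the only possibility.

Now suppose that $J\neq\emptyset$. For $i\in J$, let $i'$ be the next element of $J$ in cyclic order, represented so that $i<i'\le i+m$. By (1) and (2), an arc of positive weight must be some $p_{i,l}$ with $i\in J$ and $i+l\le i'$. These arcs have distinct heads. So the only candidate is
$$z_{i,l}=r_{i+l}\qquad(i\in J,\ 2\le l\le i'-i),$$
with all other weights zero.

We check that it works. Equations (4) and (5) give
$$r_{i+1}=w_i=0,\qquad D_{i+2}=y_i/2,\qquad D_{i'}=r_{i'}.$$
For odd $j$ with $i<j<i'$ we have $y_j=0$, so $w_j=D_{j+2}$ and $D_j=r_j+r_{j+1}+D_{j+2}$. Consequently
$$D_j=r_j+r_{j+1}+\dots+r_{i'}\qquad(j\text{ odd},\ i<j\le i').$$
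Taking $j=i+2$ and using $r_{i+1}=0$ proves (1).

For (2), suppose that $z_{i,l}>0$. An odd index $j$ covered by $p_{i,l}$ lies strictly between $i$ and $i'$, so $y_j=0$. If an even index $j+1$ is covered, then $w_j=D_{j+2}\ge r_{i+l}>0$, so $y_{j+1}=0$ by (4).

This completes the proof of Proposition 7. ∎

## 4. Two blocks, and the proof of Theorem 1

**Proposition 8.** There are blocks with parameters $(7,122,1421)$ and $(9,458,9005)$.

The point is that $122<2^7$ and $458<2^9$.

*Proof.* We use $Y_7$ and $Y_9$, together with the odd numbers
$$(a_1,\dots,a_9)=(1,5,7,9,19,37,75,149,299).$$

*Subset sums.* The subset sums of $1,5,7,9$ are the sixteen distinct numbers
$$0,1,5,6,7,8,9,10,12,13,14,15,16,17,21,22 .$$
The totals of the first four, five, …, nine terms are $22,41,78,153,302,601$. So each term after the fourth equals $S-3$ or $S-4$, where $S$ is the total of the preceding terms.

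The numbers $2,3,4$ are never subset sums. By complementation, $S-4,S-3,S-2$ are not subset sums of the preceding terms. A sum that uses the new term is either one of these three numbers or exceeds $S$. By induction, all subset sums of $a_1,\dots,a_9$ are distinct.

Moreover, $18=22-4$ and $74=78-4$ are not subset sums, since $a_5=19$ and $a_7=75$ already exceed them.

*The homomorphism.* Let $a=(a_1,\dots,a_k)$ and $b=a+nc$, with the following data.

| $k$ | $n$ | $c$ | $b$ |
|---|---|---|---|
| 7 | 122 | $(5,5,3,3,1,1,-1)$ | $(611,615,373,375,141,159,-47)$ |
| 9 | 458 | $(7,7,5,5,3,3,1,1,-1)$ | $(3207,3211,2297,2299,1393,1411,533,607,-159)$ |

Define $\varphi(u)=\frac12\langle b,u\rangle$ for $u\in C$. All entries of $b$ and $c$ are odd, and $u$ has even coordinate sum. Hence $\varphi$ is integer-valued and
$$2\varphi(u)\equiv\langle a,u\rangle\pmod{2n}.\tag{6}$$

By Lemma 6 and the identity $e_A=-e_{I\setminus A}$, every element of $E(Y_k)$ is, up to sign, of one of three types:

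- **(i)** $e_A$, with $A\subseteq\{1,\dots,k\}$ of even size;
- **(ii)** $e_i-e_j$, with $1\le i,j\le k$ and $b_i>b_j$;
- **(iii)** $e_i-e_0=e_i+(e_1+\dots+e_k)$, with $1\le i\le k$.

The map $\varphi$ is positive on every nonzero vector in this list, so the list contains $E^+(Y_k)$. The largest value of $\varphi$ on the list is $\frac12(\sum_i b_i+\max_i b_i)$. This equals $\frac12(2227+615)=1421$ for $k=7$, and $\frac12(14799+3211)=9005$ for $k=9$.

*Injectivity.* By (6), it remains to show that the numbers $\langle a,u\rangle$ are distinct modulo $2n$ for the listed vectors.

Type (i) gives distinct subset sums. They lie in $[0,153]$ for $k=7$ and in $[0,601]$ for $k=9$.

The positive values of type (ii) are $5-1=4$, $9-7=2$, $37-19=18$ and, when $k=9$, $149-75=74$. None of them is a subset sum. The other values of type (ii) are the negatives of the following distinct numbers. The last two rows occur only for $k=9$.

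| larger term | differences |
|---|---|
| 7 | 2, 6 |
| 9 | 4, 8 |
| 19 | 10, 12, 14, 18 |
| 37 | 28, 30, 32, 36 |
| 75 | 38, 56, 66, 68, 70, 74 |
| 149 | 112, 130, 140, 142, 144, 148 |
| 299 | 150, 224, 262, 280, 290, 292, 294, 298 |

After subtracting $2n$, the values of type (iii) are the negatives of
$$90,86,84,82,72,54,16\qquad(k=7),$$
$$314,310,308,306,296,278,240,166,16\qquad(k=9).$$
None of these occurs in the table.

We have found pairwise distinct representatives, lying in $[-90,153]$ for $k=7$ and in $[-314,601]$ for $k=9$. Each of these intervals contains exactly $2n$ integers, so the residues are distinct. ∎

*Proof of Theorem 1.* (a) Apply Lemma 5 to the block $(7,122,1421)$ followed by $d-7$ copies of the line. The resulting block has height $1421+122(2^{d-7}-1)$. By Lemma 4,
$$\nu(T^d)\le 2\bigl(1421+122(2^{d-7}-1)\bigr)+1=61\cdot2^{d-5}+2599 .$$
This is less than $2^{d+1}-1$ exactly when $3\cdot2^{d-5}>2600$, that is, when $d\ge15$.

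(b) The blocks $(9,458,9005)$ and $(1,2,1)$ both satisfy $h\le20(n-1)$. Lemma 5 preserves this inequality, because $(n_1-1)+n_1(n_2-1)=n_1n_2-1$.

Write $d=9q+j$ with $0\le j\le8$, and multiply $q$ copies of the first block by $j$ copies of the second. Since $458<1.976^9$, Lemma 4 gives
$$\nu(T^d)\le40\cdot458^q\,2^j\le40\,(2/1.976)^8\cdot1.976^{\,d}<45\cdot1.976^{\,d}.\qquad∎$$

## 5. Proof of Theorem 2

Let $d$ be large and put $\varepsilon=d^{-3}$. The saving comes from the fact that two random points of a high-dimensional ball are at distance about $\sqrt2$ times its radius.

**Step 1: a lattice.** This step is the standard averaging argument from lattice coding; compare [7].

Let $R$ be the radius of a Euclidean ball of volume $\varepsilon/8$, and put $\theta=3\sqrt{(\ln d)/d}$. Let $\Omega$ be the closed ball about $0$ of radius $R/\sqrt{2+2\theta}$. Then
$$\operatorname{vol}\Omega=\tfrac\varepsilon8(2+2\theta)^{-d/2}=2^{-d/2-O(\sqrt{d\log d})}.$$

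Let $\xi,\eta$ be independent uniform points of $\Omega$. If $|\xi-\eta|>R$, then the cosine of the angle between them is less than $-\theta$. The standard bound for spherical caps gives
$$\Pr(|\xi-\eta|>R)\le e^{-d\theta^2/2}=d^{-9/2}\le\varepsilon/4 .$$

The function $g(x)=\Pr(|\xi-\eta-x|\le R)$ is continuous and compactly supported, with integral $\varepsilon/8$. Siegel's mean value theorem [10] states that the average of $\sum_{\lambda\in\Lambda\setminus0}g(\lambda)$ over lattices $\Lambda$ of covolume one is $\int g$. Fix such a lattice for which the sum is at most $\varepsilon/4$.

Let $Q$ be the open Voronoi cell of $\Lambda$. It is convex and symmetric, and it injects into $\mathbb R^d/\Lambda$. A point of norm at most $R$ outside $Q$ is within distance $R$ of a nonzero lattice point. Therefore
$$\Pr(\xi-\eta\notin Q)\le\varepsilon/2 .\tag{7}$$
Call a pair of points *bad* if their difference is not in $Q$.

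**Step 2: a convex body.** Put
$$U=\{x\in\Omega:\Pr(x-\eta\in Q)\ge1-\varepsilon\}.$$
Convolutions of log-concave functions are log-concave [9], so $U$ is convex. It is also compact and symmetric. By (7) and Markov's inequality, $\operatorname{vol}U\ge\frac12\operatorname{vol}\Omega$. Hence each fixed $x\in U$ forms a bad pair with a uniform point of $U$ with probability at most $2\varepsilon$.

The set $U$ injects into $\mathbb R^d/\Lambda$. Indeed, if $x,x+\lambda\in U$ with $\lambda\in\Lambda$, then both $x-\eta$ and $x+\lambda-\eta$ lie in $Q$ for some $\eta$. This forces $\lambda=0$.

**Step 3: the vertices.** Choose
$$n=\lceil d^2/\operatorname{vol}U\rceil\le2^{d/2+O(\sqrt{d\log d})}$$
independent uniform points of $\mathbb R^d/\Lambda$, and let $V\subset\mathbb R^d$ be their preimage. Put $\mu=n\operatorname{vol}U\in[d^2,d^2+1]$ and $\delta=1/(6d)$.

Take a maximal $\Lambda$-periodic set $N$ such that the sets $x+\frac\delta2U$, for $x\in N$, are disjoint. Then $N+\delta U=\mathbb R^d$. By volume, $N$ has at most $(12d)^d/\operatorname{vol}U=e^{O(d\log d)}$ orbits.

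We claim that the following holds with positive probability.

> $(*)$ For every $x_0\in N$, some point of $V\cap(x_0+(1-3\delta)U)$ forms no bad pair with any point of $V\cap(x_0+U)$.

Fix $x_0$. The number $M$ of points of $V$ in $x_0+U$ is binomial with mean $\mu$. The number in the smaller body is binomial with mean $(1-3\delta)^d\mu\ge\mu/2$. By Chernoff's inequality, except with probability $e^{-\Omega(d^2)}$, we have $M\le2\mu$ and the smaller body contains at least $\mu/4$ points.

Condition on a value $M\le2\mu$. Listed in sampling order, the $M$ points are independent and uniform in $x_0+U$. Given the earlier points, each point has an earlier bad partner with probability at most $4\varepsilon\mu=O(1/d)$. So the probability that at least $\mu/8$ points have an earlier bad partner is at most
$$2^{2\mu}(4\varepsilon\mu)^{\mu/8}\le e^{-\mu}.$$
By symmetry, the same bound holds for later partners.

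Outside these events, fewer than $\mu/4$ of the $M$ points have a bad partner among them. Thus $(*)$ fails at $x_0$ with probability $e^{-\Omega(d^2)}$. A union bound over the orbits of $N$ proves the claim. Fix $V$ satisfying $(*)$.

**Step 4: the complex.** Choose a convex polytope $W$ with $(1-2\delta)U\subseteq W\subseteq(1-\delta)U$. Let $\tilde K$ consist of the subsets of $V$ that lie in a translate of $W$ and contain no bad pair. This complex is locally finite and $\Lambda$-invariant.

A vertex $v$ and its neighbours all lie in $v+Q$. So Lemma 3 gives a simplicial quotient $K=\tilde K/\Lambda$ with at most $n$ vertices. It remains to show that $\tilde K$ is contractible, since then $|K|$ is a $K(\mathbb Z^d,1)$.

For $x\in\mathbb R^d$, let $\tilde K_x$ be the subcomplex of simplices contained in $x+W$. Choose $x_0\in N$ with $x-x_0\in\delta U$. Then
$$x_0+(1-3\delta)U\subseteq x+W\subseteq x_0+U .$$
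By $(*)$, the complex $\tilde K_x$ is a nonempty cone.

For a nonempty simplex $\sigma\in\tilde K$, the set $P_\sigma=\{x:\sigma\subseteq x+W\}$ is a nonempty convex polytope. Consider the locally finite polyhedron
$$Z=\bigcup_\sigma|\sigma|\times P_\sigma\subseteq|\tilde K|\times\mathbb R^d .$$
Both projections are proper and surjective. The fibre over $x\in\mathbb R^d$ is $|\tilde K_x|$. The fibre over a point in the relative interior of $\sigma$ is $P_\sigma$.

By Smale's Vietoris theorem [11], a proper surjection of locally finite polyhedra whose fibres are contractible compact polyhedra is a homotopy equivalence. Hence $|\tilde K|\simeq Z\simeq\mathbb R^d$, and so $|K|\simeq T^d$. ∎

## References

1. P. Arnoux and A. Marin, *The Kühnel triangulation of the complex projective plane from the view point of complex crystallography, II*, Mem. Fac. Sci. Kyushu Univ. Ser. A 45 (1991), 167–244.
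2. X. Chang, *The minimum number of vertices of a triangulation of $\mathbb{RP}^5$*, arXiv:2610.25171.
3. M. Dutour Sikirić and A. Garber, *Periodic triangulations of $\mathbb Z^n$*, arXiv:1810.10911.
4. F. Frick, K. Hosseini, E. Myzelev, A. Narnapatti and A. Vasileuski, *A topological Figiel–Lindenstrauss–Milman theorem and its applications*, arXiv:2609.10402.
5. W. Kühnel and G. Lassmann, *Combinatorial $d$-tori with a large symmetry group*, Discrete Comput. Geom. 3 (1988), 169–176.
6. S. Lee, G. Lim and E. Nevo, *The minimum size of the 3-dimensional torus*, arXiv:2611.15358.
7. H.-A. Loeliger, *Averaging bounds for lattices and linear codes*, IEEE Trans. Inform. Theory 43 (1997), 1767–1773.
8. F. H. Lutz, *Triangulated manifolds with few vertices: Combinatorial manifolds*, arXiv:math/0506372.
9. A. Prékopa, *On logarithmic concave measures and functions*, Acta Sci. Math. (Szeged) 34 (1973), 335–343.
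10. C. L. Siegel, *A mean value theorem in geometry of numbers*, Ann. of Math. 46 (1945), 340–347.
11. S. Smale, *A Vietoris mapping theorem for homotopy*, Proc. Amer. Math. Soc. 8 (1957), 604–610.
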